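# Stable shock formation for symmetrizable hyperbolic systems in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that shock formation is stable for general quasilinear symmetrizable hyperbolic systems in any space dimension, under perturbations of both the data and the equation. No symmetry or small amplitude is assumed. The shocking speed need not be the fastest, and the other speeds may cross. As a consequence, on any manifold, one simple genuinely nonlinear eigenvalue at one point yields an open set of data that form a point shock with the self-similar Burgers profile. Applications include the Euler equations on every closed Riemannian manifold, fast and slow waves in magnetohydrodynamics, elastic waves, and the Einstein–Euler system.

## 1. Introduction

Consider

$$\partial_tu+\sum_{j=1}^dA^j(t,x,u)\,\partial_{x_j}u=F(t,x,u),\tag{1}$$

where $u$ takes values in an open set $\Omega\subset\mathbb R^D$. The coefficients are smooth. We assume there is a smooth symmetric positive definite $S(t,x,u)$ such that every $SA^j$ is symmetric.

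### Previous results

In one dimension, gradient blow-up for genuinely nonlinear systems is due to Lax and John [1]. Anderson, Chaturvedi and Graham [2] proved that shock formation is stable near simple waves of general one-dimensional systems, with smoothness in characteristic coordinates.

In several dimensions, Sideris [3] proved breakdown without identifying its mechanism. The constructive results concern equations with special structure.

- Alinhac [4] and Christodoulou [5] treated quasilinear wave equations and irrotational fluids.
- Luk–Speck [6] and Buckmaster–Shkoller–Vicol [7] treated the Euler equations with vorticity and entropy. Portions of the maximal development are constructed in [8]. Klainerman, Wang, Yang and Yu [9] proved that small compactly supported irrotational data in three dimensions form shocks.
- An, Chen, Qi and Su [10] extended the method of [7] to the round sphere $\mathbb S^2$.
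- Speck [11] treated the fastest wave in a class of two-dimensional wave systems, and a class of transport equations coupled to symmetric hyperbolic subsystems.
- For magnetohydrodynamics (MHD), An, Chen and Yin [12] proved shock formation in plane symmetry.
- For Einstein–Euler, Rendall and Ståhl [13] proved breakdown in plane symmetry. Anderson and Luk [14] have announced work in progress on stable shock formation.

To my knowledge, no stable shock formation theorem was known for general systems (1) with $d\ge2$. This paper proves one.

### Results

We first work on a flat torus $\mathbb T^d$ with coordinates $x=(x_1,y)$. The index $a$ runs over $2,\dots,d$ and is summed when repeated. Subscripts $t,\alpha,a$ on functions denote derivatives.

**Definition.** Let $3\le m\le\infty$. A smooth solution $u$ on $[0,T)\times\mathbb T^d$ *forms a $C^m$ shock at time $T$* if there is a smooth $\phi(t,\alpha,y)$, with $\phi-\alpha$ periodic, such that

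$$U(t,\alpha,y)=u(t,\phi(t,\alpha,y),y),\qquad \mu=\phi_\alpha$$

satisfy the following.

1. $U$ and $\phi$ extend to $C^m$ functions on $[0,T]\times\mathbb T^d$, with $U\in\Omega$.
2. At every point of $[0,T]\times\mathbb T^d$, $\phi_t$ is a simple eigenvalue of $(A^1-\phi_aA^a)(t,\phi,y,U)$.
3. $\mu>0$ for $t<T$, the set $\Sigma=\{\mu(T,\cdot)=0\}$ is nonempty, and $\mu_t<0$ on $\Sigma$.

The shock is *extreme* if this eigenvalue is the largest or the smallest one. It is *admissible* if it is extreme or if $\Sigma$ contains no segment parallel to the $\alpha$-axis. It is *nondegenerate* if $\Sigma$ is a single point, at which the Hessian of $\mu(T,\cdot)$ is positive definite. Nondegenerate shocks are admissible.

Thus the characteristic hypersurfaces $\alpha=\text{const}$ collapse at time $T$. Proposition 1 below shows that $u$ stays bounded while $\|\nabla_xu(t)\|_\infty\asymp(T-t)^{-1}$. A nondegenerate shock is a single $C^{1/3}$ cusp with a Burgers profile.

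Neighbourhoods refer to the $C^\infty$ topology, on compact sets in the case of the coefficients $(A^j,F,S)$. A neighbourhood therefore restricts only finitely many derivatives.

**Theorem A (stability).** *Let $\bar u$ form an admissible $C^\infty$ shock at time $\bar T$, and let $3\le m<\infty$. For all data and coefficients in a neighbourhood of those of $\bar u$, the solution forms a $C^m$ shock at some time $T$. As the data and coefficients converge to those of $\bar u$, we have $T\to\bar T$ and $\sup_{t\le T}\Delta(t)\to0$, where*

$$\Delta(t)=\max_{|\gamma|\le m}\big\|\partial^\gamma_{t,\alpha,y}(U,\phi)(t)-\partial^\gamma_{t,\alpha,y}(\bar U,\bar\phi)(\min(t,\bar T))\big\|_{\infty}.$$

*If the shock of $\bar u$ is extreme or nondegenerate, then all solutions in one neighbourhood form $C^\infty$ shocks of the same kind.*

Now let $\mathcal M$ be a closed manifold. Consider a symmetrizable system for sections of a vector bundle over $\mathcal M$, of the form (1) in local coordinates.

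**Theorem B (existence on any manifold).** *Let $u_b$ be a smooth solution on $[0,t_b]\times\mathcal M$. Suppose that for some point $x_0$ and covector $\xi\neq0$, the matrix $\sum\xi_jA^j(0,x_0,u)$ has at $u=u_b(0,x_0)$ a simple eigenvalue $\lambda$, with eigenvector $r$, such that $r\cdot\nabla_u\lambda\ne0$.*

*Then there are smooth data $u_0$, equal to $u_b(0)$ outside an arbitrarily small neighbourhood of $x_0$ and arbitrarily close to $u_b(0)$ in $C^0$, with the following property. For every datum in a neighbourhood of $u_0$, the solution $u$ is smooth on $[0,T]\times\mathcal M$ except at one point $(T,x_*)$. In suitable coordinates near that point, $u-u_b$ coincides with a solution forming a nondegenerate $C^\infty$ shock.*

The only hypothesis of Theorem B is Lax's genuine nonlinearity condition at one point. Section 7 gives the physical applications. Our results stop at the first singular time, and the number of derivatives needed depends on the reference solution.

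### Method

The core is an a priori estimate: a $C^m$ bound on $(U,\phi)$ implies a $C^{m+1}$ bound, uniformly up to the shock. Put $\tau=T-t$.

Section 3 shows that at very high order a spatial derivative in $(\alpha,y)$ costs at most $\tau^{-3/5}$, whatever the system. This is because, of the two critical commutators, one has the universal size $-\mu_t/\mu\le1/\tau+O(1)$ and the other cancels. Since $3/5<1$, Section 4 can treat transverse derivatives as time-integrable errors in a one-dimensional estimate.

Several ingredients are borrowed. The blow-up system, the good unknown and the ghost weight are due to Alinhac [4, 15]. Singular top-order energies appear in [5], and damping at high order from scaling weights appears in [7]. Combining singular high-order bounds with interpolation follows the strategy of [16] for Big Bang singularities.

## 2. Characteristic coordinates

Order the eigenvalues of $A^1-p_aA^a$. By connectedness, $\phi_t$ is always the same one, which we call $\lambda(t,x,u,p)$. It is smooth where it is simple. Put

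$$N=A^1-\phi_aA^a-\phi_tI,\qquad \mathcal L=\mu(\partial_t+A^a\partial_a)+N\partial_\alpha .$$

In the original coordinates, $\mathcal L=\mu(\partial_t+\sum A^j\partial_{x_j})$. The equations become

$$\mu(U_t+A^aU_a-F)+NU_\alpha=0,\tag{2}$$

$$\phi_t=\lambda(t,\phi,y,U,\nabla_y\phi).\tag{3}$$

The matrix $N$ is self-adjoint for the inner product $\langle V,W\rangle_S=SV\cdot W$. Let $\Pi_0,\Pi_+,\Pi_-$ be its spectral projections for the zero, positive and negative eigenvalues. Since zero is a simple eigenvalue, all three are smooth functions of $(t,\phi,y,U,\nabla_y\phi)$, even if other eigenvalues cross.

We write $\nabla=(\partial_\alpha,\nabla_y)$ and $(\partial_0,\partial_1,\dots,\partial_d)=(\partial_t,\nabla)$, with unit multi-indices $e_0,\dots,e_d$. Norms of $\phi$ mean norms of $\phi-\alpha$. The $C^m$ norms include time derivatives, and integrals use $d\alpha\,dy$.

**Proposition 1.** *If $u$ forms a $C^3$ shock, then $u$ is bounded, $\|\nabla_xu(t)\|_\infty\asymp\tau^{-1}$, and*

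$$\nabla_xu=\mu^{-1}\,\Pi_0U_\alpha\otimes(1,-\nabla_y\phi)+O(1).\tag{4}$$

*Suppose the shock is $C^\infty$ and nondegenerate, with $\Sigma=\{0\}$. Put $x_*=(\phi(T,0),0)$, $r_*=U_\alpha(T,0)$ and $\nu=-\mu_t(T,0)$. Let $\mathcal H$ be the quadratic Taylor polynomial of $\mu(T,\cdot)$ at $0$. Then $r_*\ne0$, $u$ is smooth up to time $T$ away from $x_*$, $u(t)$ is bounded in $C^{1/3}$, and*

$$u(T,x_*+(s,0))=u(T,x_*)+\big(6s/\mu_{\alpha\alpha}(T,0)\big)^{1/3}r_*+O(|s|^{2/3}).$$

*Moreover, with $y=\tau^{1/2}b$, locally uniformly in $(s,b)$ as $t\to T$,*

$$\tau^{-1/2}\big[u(t,\phi(t,0,y)+\tau^{3/2}s,y)-U(t,0,y)\big]\to W(s,b)\,r_*,$$

*where the self-similar Burgers profile $W$ solves the cubic equation $s=\int_0^W(\nu+\mathcal H(\alpha,b))\,d\alpha$.*

*Proof.* We have $\partial_{x_1}u=U_\alpha/\mu$ and $\partial_{x_a}u=U_a-\phi_aU_\alpha/\mu$. By (2), $NU_\alpha=O(\mu)$, which gives (4). Condition 3 gives $\mu\gtrsim\tau$, hence the upper bound on $\nabla_xu$.

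On $\Sigma$ both $\mu$ and $\nabla\mu$ vanish. Differentiating (3) in $\alpha$ gives $\lambda_u\cdot U_\alpha=\mu_t\neq0$ there. Since $\mu\lesssim\tau$ at a fixed point of $\Sigma$, the lower bound follows.

In the nondegenerate case $\mu\gtrsim\operatorname{dist}(\alpha,0)^2$. Hence $|\phi(t,\alpha,y)-\phi(t,\alpha',y)|\gtrsim|\alpha-\alpha'|^3$ for $|\alpha-\alpha'|\le1$, and the inverse change of variables is uniformly $C^{1/3}$. It is smooth where $\mu>0$. The last two formulas follow from Taylor expansion of $U$ and $\phi$, using $\tau^{-1}\mu(t,\tau^{1/2}\alpha,\tau^{1/2}b)\to\nu+\mathcal H(\alpha,b)$. ∎

## 3. The high-order estimate

In Sections 3 and 4, $(U,\phi)$ is any smooth solution of (2)–(3) on $[0,T)\times\mathbb T^d$. The time $T$ need not be singular. We assume that $(t,\phi,y,U,\nabla_y\phi)$ stays in a compact set $\mathcal K$ on which $\lambda$ is simple, and:

**(H1)** $B_0^{-1}\le T\le B_0$, $\ \mu\ge\tau/B_0$, and $\|(U,\phi)\|_{C^2}\le B_0$. The $C^2$ norms of $A^j,F,S,S^{-1},\lambda$ on $\mathcal K$ are at most $B_0$.

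**(H2)** $\|(U,\phi)\|_{C^m}\le B$, where $m\geq 3$.

Constants $C_0$ depend only on $B_0,d,D$. Constants $C$, and those in $\lesssim$ and $O(\cdot)$, may also depend on $B$, $m$, the torus, the order of differentiation, the spectral gap at $\lambda$, finitely many derivatives of the coefficients on $\mathcal K$, and finitely many derivatives of $(U,\phi)$ at $t=0$.

Since $\mu$ is positive and bounded in $C^2$, Taylor's formula gives

$$|\nabla\mu|\lesssim\mu^{1/2},\qquad -\mu_t\le\frac\mu\tau+C\tau.\tag{5}$$

The second inequality is $0\le\mu(T^-)\le\mu+\tau\mu_t+C\tau^2$. Its coefficient $1$ is essential.

Fix

$$\delta=\tfrac1{30},\qquad\theta_0=1+\delta,\qquad\theta_1=\tfrac12+2\delta,\qquad\theta_a=\tfrac12+3\delta=\tfrac35 .$$

**Proposition 2.** *There is $m_0\ge2d+10$, depending only on $B_0,d,D$, such that if $m\ge m_0$, then*

$$\tau^{\theta\cdot\gamma}\,|\partial^\gamma(U,\phi)|\lesssim\tau^3\qquad\text{for every }|\gamma|\ge m.\tag{6}$$

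*Proof.* Put $g=U_\alpha/\mu=\partial_{x_1}u$, so that $|g|\le C_0/\tau$. For $|\beta|\ge m$ define

$$\rho_\beta=\tau^{\theta\cdot\beta-d-4},\qquad\psi_\beta=\partial^\beta\phi,\qquad V_\beta=\partial^\beta U-\psi_\beta\, g .$$

Note that $\rho_\beta\lesssim\tau$. We prove by induction on $k\ge m$ that

$$E_k=\sum_{|\beta|=k}\int\mu\rho_\beta^2\big(|V_\beta|_S^2+k\tau^{-2}\psi_\beta^2\big)\lesssim1 .$$

Suppose this holds at orders $m,\dots,k-1$; there is no hypothesis when $k=m$. At those orders, $\|\partial^\gamma(U,\phi)\|_{L^2}\lesssim\tau^{d+7/2-\theta\cdot\gamma}$. The embedding $H^d(\mathbb T^d)\subset L^\infty$ then gives (6) for $m\le|\gamma|\le k-1-d$. So completing the induction proves the proposition.

Since $(k+2)/2\le k-1-d$, these bounds and (H2) give

$$\tau^{\theta\cdot\gamma}|\partial^\gamma(U,\phi)|\lesssim\tau^{\theta_1\min(|\gamma|,3)}\qquad\text{for }1\le|\gamma|\le\tfrac{k+2}2.\tag{7}$$

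Set

$$Q=1+\sum_{m\le|\gamma|\le k}\rho_\gamma\big(|\partial^\gamma U|+\tau^{-1}|\partial^\gamma\phi|\big),\qquad\text{so that}\quad\int\mu Q^2\lesssim1+E_k .$$

Fix $|\beta|=k$ and write $V,\psi,\rho$ for $V_\beta,\psi_\beta,\rho_\beta$.

**Step 1: remainders.** Call $R$ a *remainder* if it is a finite sum of terms $c\,\partial^{\gamma_1}f_1\cdots\partial^{\gamma_l}f_l$, where:

- $c$ is bounded and each $f_j$ is $\phi$ or a component of $U$;
- $1\le|\gamma_j|\le k$, and $|\gamma_j|\le k-1$ if $f_j$ is a component of $U$;
- $\sum\gamma_j\le\beta+e_1+e_i$ for some $i$.

We claim that

$$\rho|R|\lesssim\tau^\delta Q\lesssim\mu\tau^{\delta-1}Q.\tag{8}$$

If all $|\gamma_j|\le m$, use (H2) and $\rho\lesssim\tau$. Otherwise let $\gamma_1$ have the largest order. Then (7) applies to the other factors. With $\gamma_*=\beta+e_1+e_i-\sum\gamma_j$,

$$\rho=\tau^{-\theta_1-\theta_i}\,\rho_{\gamma_1}\,\tau^{\theta\cdot\gamma_*}\prod_{j\ge2}\tau^{\theta\cdot\gamma_j}.$$

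The total order of $\gamma_*,\gamma_2,\dots,\gamma_l$ is $k+2-|\gamma_1|$. This is at least $3$ if $f_1$ is a component of $U$, and at least $2$ if $f_1=\phi$. So $\rho$ times the term is at most

$$C\tau^{-\theta_1-\theta_0}\big(\tau^{3\theta_1}+\tau^{2\theta_1+1}\big)Q\lesssim\tau^{3\delta}Q,$$

which proves (8).

**Step 2: the equation for $V$.** Written out, (2) is

$$\phi_\alpha U_t-\phi_tU_\alpha+A^a(\phi_\alpha U_a-\phi_aU_\alpha)+A^1U_\alpha-\phi_\alpha F=0,$$

with $A^j,F$ evaluated at $(t,\phi,y,U)$. Apply $\partial^\beta$. Since $U_t+A^aU_a-F=-Ng$, the terms containing a derivative of order $k+1$ are

$$\mathcal L\partial^\beta U-(\psi_\alpha N+\mu\psi_t+\mu\psi_aA^a)g=\mathcal LV+\psi\,\mathcal Lg .$$

Collecting also the terms with a derivative of $U$ of order $k$, we get

$$\mathcal LV+\psi\,\mathcal Lg+G\,\partial^\beta U+\sum_{i=0}^d\beta_i\big[(\partial_i\mu)\partial_t+\partial_i(\mu A^a)\partial_a+(\partial_iN)\partial_\alpha\big]\partial^{\beta-e_i}U=R.\tag{9}$$

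Here $R$ is a remainder. The term $G\,\partial^\beta U$ arises when all $k$ derivatives fall on the argument $U$ of a coefficient, so $|G|\le C_0$. Differentiating (1) in $x_1$ gives

$$|\mathcal Lg|\le C_0\mu(1+|\nabla_xu|)^2\le C_0/\mu .$$

For the sum in (9), use (5) and $\rho|\partial^{\beta-e_i+e_j}U|\le\tau^{\theta_i-\theta_j}Q$. After multiplication by $\rho$, the terms obey these bounds, up to constants:

| Term | Bound |
|---|---|
| $(\partial_i\mu)\partial_t$, $i\ge1$ | $\mu^{1/2}\tau^{-1/2+\delta}Q$ |
| $\partial_i(\mu A^a)\partial_a$, $i\ge1$ | $\mu^{1/2}\tau^{-\delta}Q$ |
| $\partial_t(\mu A^a)\partial_a$ | $\tau^{1/2-2\delta}Q$ |
| $(\partial_iN)\partial_\alpha$, $i\ne1$ | $\tau^\delta Q$ |

Each is $O(\mu\tau^{\delta-1}Q)$, because $\mu\gtrsim\tau$. Two terms remain, namely $\beta_0\mu_t\partial^\beta U$ and $\beta_1N_\alpha\partial^\beta U$. Substituting $\partial^\beta U=V+\psi g$ and using $1\le B_0\mu/\tau$, we obtain

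$$\mathcal LV=-\beta_0\mu_tV-\beta_1N_\alpha V+f,\qquad\rho|f|\le C_0\frac\mu\tau\,\rho\Big(|V|+k\frac{|\psi|}\tau\Big)+C\mu\tau^{\delta-1}Q.\tag{10}$$

**Step 3: the $N_\alpha$ term cancels.** Differentiating $N\Pi_0=0$ and using $\Pi_0N=0$ gives $\Pi_0N_\alpha\Pi_0=0$. The projection $\Pi_0$ is $S$-orthogonal, and $|V-\Pi_0V|\lesssim|NV|$. Hence

$$|\langle V,N_\alpha V\rangle_S|\lesssim|V|\,|NV| .$$

If $\beta_1\ge1$, applying $\partial^{\beta-e_1}$ to (2) gives

$$N\partial^\beta U=-\mu(\partial_t+A^a\partial_a)\partial^{\beta-e_1}U+R$$

with another remainder $R$. Also $Ng$ is bounded, by (2). Therefore

$$\rho|NV|\lesssim(\mu\tau^{\theta_1-\theta_0}+\tau^\delta+\tau)Q\lesssim\mu\tau^{\delta-1}Q,$$

and so

$$\beta_1\rho^2|\langle V,N_\alpha V\rangle_S|\lesssim\mu\tau^{\delta-1}Q^2.\tag{11}$$

**Step 4: the equation for $\psi$.** Applying $\partial^\beta$ to (3) gives

$$(\partial_t-\lambda_{p_a}\partial_a)\psi=\lambda_u\cdot(V+\psi g)+R',\qquad\rho|R'|\lesssim\tau^\delta Q.\tag{12}$$

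To check the bound, write each term of $R'$ as $c\prod\partial^{\gamma_j}f_j$. Now $f_j$ is a component of $U$, $\phi$ or $\nabla_y\phi$. We have $|\gamma_j|\geq1$, $\sum\gamma_j\le\beta$, and $|\gamma_j|\le k-1$ unless $f_j=\phi$.

Let the first factor be the derivative of $(U,\phi)$ of highest order. If that order is at most $m$, use (H2) and $\rho\lesssim\tau$. Otherwise (7) gives $\tau^{\theta\cdot\gamma_j}|\partial^{\gamma_j}f_j|\lesssim\tau^{1/2}$ for $j\ge2$. If $f_1$ is a component of $U$, then $\gamma_1\ne\beta$, and the weighted term is $O(\tau^{1/2}Q)$. In the other cases $\rho_{\gamma_1}|\partial^{\gamma_1}f_1|\lesssim\tau^{2/5}Q$. This proves (12).

**Step 5: the energy inequality.** The matrices $SA^a$ and $SN$ are symmetric. The first derivatives of $\mu$, $\mu S$, $\mu SA^a$, $SN$ and $\mu\lambda_{p_a}$ are bounded by $C_0$, hence by $C_0\mu/\tau$. Integration by parts gives

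$$\frac d{dt}\int\mu|V|_S^2\le\frac{C_0}\tau\int\mu|V|_S^2+2\int\langle V,\mathcal LV\rangle_S,$$

$$\frac d{dt}\int\mu\psi^2\le\frac{C_0}\tau\int\mu\psi^2+2\int\mu\psi\,(\partial_t-\lambda_{p_a}\partial_a)\psi .$$

Insert (10)–(12). By (5), the first term on the right of (10) contributes at most $(2\beta_0/\tau+C)\int\mu|V|_S^2$. The weight satisfies

$$(\rho^2)'=-\frac{2(\theta\cdot\beta-d-4)}{\tau}\rho^2,\qquad\text{and}\qquad\theta\cdot\beta-\beta_0\ge\delta k .$$

The cross terms from (10) and (12) are controlled by

$$k|V|\frac{|\psi|}\tau\le\sqrt k\,\big(|V|^2+k\tau^{-2}\psi^2\big).$$

Summing over $|\beta|=k$ yields

$$E_k'\le\frac{C_0\sqrt k-2\delta k}\tau\,E_k+C\tau^{\delta-1}(1+E_k).$$

Choose $m_0$ so that $C_0\sqrt k\le2\delta k$ for all $k\ge m_0$. Since $\tau^{\delta-1}$ is integrable and $E_k(0)\lesssim1$, Grönwall's inequality gives $E_k\lesssim1$. ∎

## 4. Gaining a derivative

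**Proposition 3.** *Assume (H1) and (H2) with $m\ge m_0$. There is a constant $K$, with the dependence allowed for $C$, such that the following holds. Suppose $q\in C^1(\mathbb T^d)$ and $L>0$ satisfy*

$$q_\alpha+L\mu\ge K\ \text{ on }[0,T)\times\mathbb T^d,\qquad\text{and }|q|\le1\text{ unless }\lambda\text{ is extreme}.\tag{13}$$

*Then $\|(U,\phi)\|_{C^{m+1}}\le B_1$, where $B_1$ depends in addition only on $L$ and $\|q\|_{C^1}$.*

*Proof.* Put $P=(\phi-\alpha,\nabla\phi)$, $X=(U,P)$ and $n=m+d+3$. Define

$$J=1+\sum_{|\beta|\le n}|\partial^\beta X|,\qquad J_1=\sum_{|\beta|\le n}|\nabla\partial^\beta X| .$$

Unmarked norms are in $L^2(\mathbb T^d)$.

**Step 1: a spatial derivative costs $\tau^{-2/3}$.** We claim that

$$\|J_1\|\lesssim\tau^{-2/3}\|J\|,\qquad\|\mu^{1/2}J_1\|\lesssim\tau^{-2/3}\|\mu^{1/2}J\|.\tag{14}$$

Let $\mathcal A_h$ denote averaging over spatial balls of radius $h$. Taylor's formula and the equivalence of norms on polynomials of degree less than $j$ give the pointwise bound

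$$|\nabla f|\le C_j\big(h^{-1}\mathcal A_h|f|+h^{j-1}\|\nabla^jf\|_\infty\big).$$

Take $f=\partial^\beta X$, $h=\tau^{2/3}$ and $j=30(n+1)$. By (6),

$$h^{j-1}\|\nabla^jf\|_\infty\lesssim\tau^{\frac23(j-1)-\frac35j-\theta_0(n+1)}\lesssim1 .$$

Thus $J_1\lesssim h^{-1}\mathcal A_hJ$. By (5), $\mu^{1/2}$ is Lipschitz in space. Since $h\lesssim\min\mu^{1/2}$, the values of $\mu$ on a ball of radius $h$ are comparable. As $\mathcal A_h$ is bounded on $L^2$, both bounds in (14) follow.

**Step 2: one-dimensional equations.** Using (3), regard $N$ and its projections as smooth functions of $(t,\alpha,y,X)$. Since $\mu>0$, equation (2) implies

$$\Pi_0(U_t+A^aU_a-F)=0 .$$

By (3), $P_t$ is an affine function of $\nabla X$ with coefficients smooth in $(t,\alpha,y,X)$.

The function $X$ is bounded in $C^{m-1}$, and $n+1<2m$. So in a product of derivatives of $X$ of total order at most $n+1$, every factor except possibly one is bounded. For $|\beta|\le n$, put $w_\beta=\Pi_0\partial^\beta U$ and $z_\beta^\pm=\Pi_\pm\partial^\beta U$. Differentiating the equations and projecting gives

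$$|\partial_tw_\beta|+|\partial_t\partial^\beta P|\lesssim J+J_1,\tag{15}$$

$$|\mu\,\partial_tz_\beta^\pm+N\partial_\alpha z_\beta^\pm|\lesssim J+\mu J_1.\tag{16}$$

**Step 3: energies.** Define

$$Y^2=1+\sum_\beta\big(\|w_\beta\|^2+\|\partial^\beta P\|^2\big),\qquad Z^2=\sum_{\beta,\pm}\|z_\beta^\pm\|^2,\qquad\mathcal Z=\sum_{\beta,\pm}\int\mu e^{\mp q}|z_\beta^\pm|_S^2 .$$

By (16) and integration by parts in $\alpha$,

$$\mathcal Z'\le\sum_{\beta,\pm}\int e^{\mp q}\Big(\mp q_\alpha\langle Nz_\beta^\pm,z_\beta^\pm\rangle_S+C|z_\beta^\pm|(J+\mu J_1)\Big),$$

where $C$ is independent of $q$. The spectral gap gives $\pm\langle Nz^\pm,z^\pm\rangle_S\gtrsim|z^\pm|^2$, and $q_\alpha\ge K-L\mu$.

If $\lambda$ is extreme, only one of the weights $e^{\mp q}$ occurs. Otherwise their ratio is at most $e^2$. In both cases we can fix $K$, independently of $q$, so that the negative term absorbs the part of $C|z_\beta^\pm|J$ that is quadratic in the $z$'s.

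From now on constants may depend on $q$ and $L$. We have $\|J\|\lesssim Y+Z$ and $\|\mu^{1/2}J\|\lesssim Y+\mathcal Z^{1/2}$. With (14) and (15), we obtain, for some $c>0$,

$$\mathcal Z'+2cZ^2\lesssim Y^2+\tau^{-2/3}\big(\mathcal Z+\mathcal Z^{1/2}Y\big),\qquad(Y^2)'\lesssim\tau^{-2/3}\big(Y^2+YZ\big).$$

Let $\mathcal G=\mathcal Z+\tau^{1/2}Y^2$. Then

$$Y^2\le\tau^{-1/2}\mathcal G,\qquad\tau^{-2/3}\mathcal Z^{1/2}Y\le\tau^{-11/12}\mathcal G,\qquad C\tau^{-1/6}YZ\le cZ^2+C'\tau^{-5/6}\mathcal G .$$

Since $\tau^{1/2}$ is decreasing, it follows that

$$\mathcal G'+cZ^2\lesssim\tau^{-11/12}\mathcal G .$$

Hence $\mathcal G\lesssim1$ and $\int_0^TZ^2\,dt\lesssim1$. Also $Y^2\lesssim\tau^{-1/2}$ is integrable. Thus $X$ is bounded in $H^n((0,T)\times\mathbb T^d)$. This space embeds in $C^{m+1}$, because $n-m-1>(d+1)/2$. ∎

Admissibility is used only to construct the weight.

**Lemma 4.** *For an admissible shock and any $K>0$, there are $q$ and $L$ satisfying (13).*

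*Proof.* It suffices to find $q$ with $q_\alpha=K+1$ on $\Sigma$, and with $|q|\le1$ in the non-extreme case. Compactness then provides $L$. In the extreme case take $q=(K+1)(\alpha-\phi(T,\alpha,y))$.

Otherwise fix $y_0$. The slice $\Sigma_{y_0}$ is a closed subset of the circle with empty interior. Choose finitely many disjoint closed arcs in its complement so that each remaining arc is shorter than $1/(K+1)$. Take a smooth periodic function of $\alpha$, bounded by $1$, which has slope $K+1$ on the remaining arcs and comes back down within the chosen arcs.

The chosen arcs also miss $\Sigma_y$ for $y$ near $y_0$. Combine these functions by a partition of unity in $y$. ∎

## 5. Proof of Theorem A

We use the standard local theory [17]. A smooth solution of (1) continues as long as it is bounded in $C^1$ and stays in a compact subset of $\Omega$. Given $u$, equation (3) is a first-order scalar equation for $\phi$. By the method of characteristics, its solution continues as long as it is bounded in $C^2$ and its arguments stay in a compact set where $\lambda$ is simple. On compact intervals of smooth existence, both solutions depend continuously on data and coefficients. We always take $\phi(0)=\bar\phi(0)$.

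**The bootstrap.** By compactness, there is $c>0$ with $\max(\bar\mu,-\bar\mu_t)\ge2c$ on $[0,\bar T]\times\mathbb T^d$. Let $\mathcal K$ be a compact neighbourhood of the range of $(t,\bar\phi,y,\bar U,\nabla_y\bar\phi)$ on which $\lambda$ is simple. For nearby coefficients it remains simple there, with a uniform gap.

Let $0<\sigma\le\eta$ be small. Let $T\le\bar T+\sigma$ be the maximal time such that, on $[0,T)$, the perturbed solution $(U,\phi)$ is smooth, $\mu>0$, and $\Delta\le\eta$. By continuous dependence we may assume $T\ge\bar T/2$.

For small $\eta$, the arguments stay in $\mathcal K$ and $\max(\mu,-\mu_t)\ge c$. Once $\mu$ falls below $c$ at a given $(\alpha,y)$, it therefore keeps decreasing at rate at least $c$. Since it is positive until time $T$,

$$\mu\ge c\min(1,T-t).\tag{17}$$

So (H1) holds with $B_0$ independent of $m,\eta,\sigma$.

**Choice of constants.** We may increase $m$ so that $m\ge m_0$. Then (H2) holds with $B=\|(\bar U,\bar\phi)\|_{C^m}+1$. The derivatives of $(U,\phi)$ at $t=0$ are determined by those of the data and coefficients. Hence the constants of Proposition 3 are uniform on a neighbourhood.

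Take $K$ from Proposition 3. By Lemma 4, choose $q$ and $L$ with $q_\alpha+L\bar\mu\ge K+1$. Fix $\eta\le1/L$. Then (13) holds for the perturbed solution, and

$$\|(U,\phi)\|_{C^{m+1}([0,T)\times\mathbb T^d)}\le B_1,$$

with $B_1$ independent of $\sigma$. Now fix $\sigma<1$ so small that

$$2\sigma\big(B_1+\|(\bar U,\bar\phi)\|_{C^{m+1}}\big)\le\eta/4 .$$

Choose $t_0\in(\bar T-\sigma,\bar T)$ with $\min\bar\mu(t_0)<c\sigma$. By continuous dependence, shrink the neighbourhood so that $T>t_0$, $\Delta\le\eta/4$ on $[0,t_0]$, and $\min\mu(t_0)<c\sigma$.

**Conclusion.** By (17), $T<t_0+\sigma<\bar T+\sigma$. Integrating the $C^{m+1}$ bound from $t_0$ gives $\Delta\le\eta/2$ on $[0,T)$. The same bound shows that $(U,\phi)$ extends in $C^m$ to time $T$.

If $\min\mu(T)>0$, then $u$ is bounded in $C^1$ and $\phi$ is bounded in $C^2$. Both then continue past $T$, contradicting maximality. So $\Sigma\ne\emptyset$, and $\mu_t\le-c$ on $\Sigma$. The solution forms a $C^m$ shock. Since $\eta$ can be taken arbitrarily small, the convergence statement follows.

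If the reference shock is extreme, so is the perturbed one. Suppose it is nondegenerate. Since $\mu(T,\cdot)$ is $C^2$-close to $\bar\mu(\bar T,\cdot)$, its zeros lie in a small ball on which its Hessian is positive definite. They are minima, so there is exactly one, and the perturbed shock is nondegenerate.

In both cases the perturbed shock is itself admissible. Apply Lemma 4 and Proposition 3 to it with $m,m+1,m+2,\dots$ in turn. The constant $B_0$ does not change, so every $C^j$ norm is finite and the shock is $C^\infty$. ∎

## 6. Proof of Theorem B

**The model.** Choose coordinates centred at $x_0$ with $\xi=dx_1$, and put $v=u-u_b$. Then $v$ solves a system of the form (1), whose coefficients we again call $A^j,F,S$, and $v=0$ is a solution.

Let $A(v)=A^1(0,0,v)$, with simple eigenvalue $\lambda(v)$ near $v=0$. Normalize the eigenvector by $r\cdot\nabla\lambda=1$. Solve $\Gamma'=r(\Gamma)$ with $\Gamma(0)=0$, so that $\lambda(\Gamma(s))=\lambda(0)+s$.

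Take a small $f\in C_c^\infty(\mathbb R^d)$ such that $f_\alpha$ attains its minimum at exactly one point, with positive definite Hessian. A small positive multiple of $-\alpha e^{-\alpha^2-|y|^2}$, cut off far from the origin, will do. Then

$$\bar U=\Gamma(f(\alpha,y)),\qquad\bar\phi=\alpha+t\big(\lambda(0)+f(\alpha,y)\big)$$

solve (2)–(3) for the system $\partial_tv+A(v)\partial_{x_1}v=0$. Since $\bar\mu=1+tf_\alpha$, this solution forms a nondegenerate $C^\infty$ shock at $\bar T=-1/\min f_\alpha$, on any sufficiently large torus.

**Rescaling.** Replace $(t,x_1,y)$ by $(\varepsilon^2t,\varepsilon^2x_1,\varepsilon y)$. The system becomes

$$\partial_tv+A^1\partial_{x_1}v+\varepsilon A^a\partial_{x_a}v=\varepsilon^2F,\tag{18}$$

with coefficients evaluated at $(\varepsilon^2t,\varepsilon^2x_1,\varepsilon y,v)$. Fix a compact neighbourhood of the range of $\bar U$. There is $c_*$ such that, for $v$ in this set and $(t,x)$ in any fixed bounded set, all propagation speeds are below $c_*$ once $\varepsilon$ is small.

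Write $Q_R=[-R,R]^d$, and take $R\ge c_*(\bar T+1)$ with $\operatorname{supp}f\subset Q_R$. On the torus of period $20R$, choose a smooth map $\iota:\mathbb T^d\to\mathbb R^d$ equal to the identity on $Q_{7R}$. Replacing $x$ by $\iota(x)$ in the coefficients of (18) gives a symmetrizable system on the torus.

As $\varepsilon\to0$, this system converges in $C^\infty$ to the model system. Fix $\varepsilon$ small. By Theorem A, all data near $\Gamma(f)$ form a nondegenerate $C^\infty$ shock for the torus system, at a time $T<\bar T+1$ and a point in the interior of $Q_{3R}$.

**Gluing.** Define $u_0=u_b(0)+\Gamma(f)$ in the rescaled chart, and $u_0=u_b(0)$ elsewhere. Consider data $u_0+\zeta$ with $\zeta$ small. Let $\chi$ be a cutoff equal to $1$ on $Q_{6R}$ and supported in $Q_{7R}$.

Let $v_{\rm in}$ be the torus solution with data $\Gamma(f)+\chi\zeta$. Let $u_b+v_{\rm out}$ be the solution on $\mathcal M$ with data $u_b(0)+\zeta$. By continuous dependence, $v_{\rm out}$ is smooth and small up to rescaled time $\bar T+1$.

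The two equations and the two data agree on $Q_{6R}\setminus Q_R$. By finite speed of propagation, $v_{\rm in}=v_{\rm out}$ on $Q_{4R}\setminus Q_{3R}$ for $t<T$. Use $v_{\rm in}$ on $Q_{4R}$ and $v_{\rm out}$ outside $Q_{3R}$. This gives the solution with data $u_0+\zeta$, and it has the stated properties. Finally, $f$ and then $\varepsilon$ may be taken arbitrarily small. ∎

The same proof works on a noncompact manifold for perturbations supported in a fixed compact set.

## 7. Applications

### Euler flow on any manifold

The compressible Euler equations on a Riemannian manifold, with or without entropy, are symmetrizable where the density $\varrho$ and sound speed $c$ are positive. The acoustic eigenvalue $\xi(v)+c|\xi|$ is simple. It is genuinely nonlinear where $\partial_\varrho(\varrho c)\ne0$, which holds for every polytropic gas.

Theorem B therefore gives stable $C^{1/3}$ point shocks on every closed Riemannian manifold, in every dimension, near any smooth background flow. The acoustic eigenvector has no entropy component, and its velocity part is parallel to $\xi^\sharp$. By (4), the vorticity and the entropy gradient remain bounded. The case of the round $\mathbb S^2$ near a constant state is the setting of [10].

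### Plane waves of any amplitude

**Corollary C.** *Let $A^j=A^j(u)$ and $F=0$. Let $\Gamma$ be an integral curve of the eigenvector field of a simple eigenvalue $\lambda$ of $A^1$. Let $f$ be smooth and periodic, and suppose $\ell=\lambda\circ\Gamma\circ f$ is not constant. If $\lambda$ is not extreme, suppose that $\ell'$ does not attain its minimum on a whole interval.*

*Then all data on $\mathbb T^d$ sufficiently close to $\Gamma(f(x_1))$ form a shock, at a time close to $-1/\min\ell'$.*

*Proof.* Apply Theorem A to $\bar U=\Gamma(f(\alpha))$ and $\bar\phi=\alpha+t\ell(\alpha)$. ∎

In three-dimensional ideal MHD, written in its standard symmetric form, the fast and slow speeds are simple when the magnetic field is neither parallel nor perpendicular to the $x_1$-axis. For a polytropic gas they are then genuinely nonlinear. So both fast and slow shock formation are stable without symmetry.

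The corollary also applies to genuinely nonlinear longitudinal waves in an isotropic hyperelastic solid near its natural state. There the first-order system is symmetrizable after a null Lagrangian is added to the stored energy.

In both examples the plane waves satisfy the divergence or curl constraints. The corollary covers all nearby data, and in particular all nearby data satisfying those constraints.

### The Einstein–Euler system

Sound is slower than light, so this application needs the non-extreme case of Theorem A.

**Corollary D.** *Consider the Einstein–Euler system with $p=c_s^2\varrho$, where $0<c_s<1$. Among smooth solutions of the constraint equations on $\mathbb T^3$, with no symmetry imposed, there is a nonempty open set whose developments form a shock. In wave coordinates the solution is smooth on $[0,T)\times\mathbb T^3$. The metric and its first two derivatives, the fluid velocity, $\varrho$ and $\varrho^{-1}$ stay bounded, while $\|\nabla_x\varrho(t)\|_\infty\asymp(T-t)^{-1}$.*

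*Proof.* Write Einstein's equations with coupling constant $\kappa$. Any $\kappa>0$ can be normalized by multiplying $\varrho$ by a constant.

We use the standard reduction in wave coordinates [18]. It gives a system (1) for the metric, its first derivatives and the fluid variables. The principal part is block diagonal, with a gravitational block and a fluid block, and $\kappa$ enters only in $F$. Solutions whose data satisfy the constraints and the wave gauge condition solve Einstein–Euler.

For $\kappa=0$, take the Minkowski metric and an acoustic simple wave near a rest state, with velocity $f(x_1)=\epsilon\sin x_1+s_0$. Its speed is $\ell=(f+c_s)/(1+c_sf)$. For small $\epsilon$ and $|s_0|\le\epsilon$, this differs from the other fluid speeds and from the gravitational speeds $0,\pm1$. Since $\ell$ is analytic, periodic and nonconstant, the wave forms an admissible $C^\infty$ shock.

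Let $E>0$ and $j$ be its initial energy and momentum densities. The momentum points along the $x_1$-axis and has the sign of $f$. So we can choose $s_0\in(-\epsilon,\epsilon)$ with $\int j=0$.

For small $\kappa>0$ we solve the constraints by the conformal method. Let $e$ be the flat metric. Since $\int j=0$, Fourier series give a smooth symmetric trace-free tensor $\Theta$ with $\operatorname{div}_e\Theta=j$. Take energy density $E$, momentum density $\omega^{-6}j$, and

$$h=\omega^4e,\qquad k=\kappa\,\omega^{-2}\Theta+\tfrac13\sqrt\Lambda\,h,$$

where $\Lambda$ is a constant. With the sign convention in which the momentum constraint reads $\operatorname{div}_hk-d\operatorname{tr}_hk=\kappa\,\omega^{-6}j$, that constraint holds. The Hamiltonian constraint becomes

$$-8\Delta_e\omega+\big(\tfrac23\Lambda-2\kappa E\big)\omega^5-\kappa^2|\Theta|^2\omega^{-7}=0 .$$

Require $\omega$ to have mean $1$. At $(\omega,\Lambda,\kappa)=(1,0,0)$, the linearization is $(\dot\omega,\dot\Lambda)\mapsto-8\Delta_e\dot\omega+\frac23\dot\Lambda$, which is invertible. The implicit function theorem and elliptic regularity give solutions with $\omega\to1$ in $C^\infty$ and

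$$\Lambda=3\kappa\,\operatorname{mean}(E)+O(\kappa^2)>0 .$$

Near a rest state, the fluid variables are smooth functions of $h$ and the energy and momentum densities. Take initial lapse $1$ and shift $0$, and determine their time derivatives from the wave gauge condition. As $\kappa\to0$, the reduced data and coefficients converge to those of the reference solution.

By Theorem A, for a fixed small $\kappa>0$, these data and all nearby solutions of the constraints form a shock. The acoustic eigenvector lies in the fluid block and has a nonzero density component. The stated bounds follow from Proposition 1 and the reduced equations. ∎
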